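\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{ques}{Question}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\gd}{\gamma d}
\newcommand{\HH}[1]{H^{#1}_{(2)}}
\newcommand{\wtx}{\widetilde{X}}
\newcommand{\whw}{\widehat{W}}
\newcommand{\vol}{\mathrm{Vol}}

\title{Topological determination of the $\Gamma$-dimension:\\
the theorems of Gromov and Siu--Beauville in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a projective manifold and $\pi_1(X)\to G$ a homomorphism to an arbitrary countable group. We prove that the $L^2$ cohomology of $G$ can survive on $X$ in one degree only, and that this degree is the $\Gamma$-dimension. In degree one this is Gromov's fibration theorem. We deduce the Siu--Beauville theorem in every dimension. A continuous map from $X$ to a closed oriented aspherical $2d$-manifold of nonzero Euler characteristic, nonzero on top cohomology, factors up to homotopy and modification through a holomorphic fibration onto a $d$-fold. We also deduce that a projective manifold whose fundamental group has positive second $L^2$ Betti number has $\Gamma$-dimension two. No linearity, curvature or holomorphic convexity is assumed.
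\end{abstract}

\section*{Introduction}

I.~R.~Shafarevich asked whether the universal covering of a projective manifold is holomorphically convex. The answer is positive for linear fundamental groups \cite{EKPR}, and a counterexample has been announced in general \cite{OAa}. A bimeromorphic form of the Remmert reduction nevertheless always exists. Throughout, $\rho:\pi_1(X)\to G$ is a homomorphism to a countable group. For a map $T\to X$ we also write $\rho$ for the induced homomorphism on $\pi_1(T)$.

\begin{theo}[\cite{Ca94}, \cite{Ko93}]\label{reduction}
Let $X$ be a compact K\"ahler manifold. There is an almost holomorphic fibration $\gamma:X\dashrightarrow S$, unique up to bimeromorphic equivalence, with the following property. An irreducible subvariety through a very general point lies in a fibre of $\gamma$ if and only if $\rho$ has finite image on the fundamental group of its normalization.
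\end{theo}

\begin{defi}
The map $\gamma$ is the $\Gamma$-reduction of $(X,\rho)$, and $\gd(X,\rho)=\dim S$ is its $\Gamma$-dimension. We write $\gd(X)$ when $\rho$ is the identity.
\end{defi}

This integer is defined by the complex structure. Its behaviour in families was questioned by J.~Koll\'ar \cite[18.4]{Ko95}. B.~Claudon conjectured that it is constant in K\"ahler families, and proved this for threefolds not of general type \cite{Cl}. Y.~Deng, C.~Mese and B.~Wang obtained lower semicontinuity in projective families with linear fundamental group \cite{DMW}. Behind these results lies a stronger question (see also \cite{De}).

\begin{ques}\label{question}
When is the $\Gamma$-dimension determined by the topology of $X$?
\end{ques}

The value $1$ is well understood. By the theorem of Y.-T.~Siu and A.~Beauville (\cite{Si87}, \cite{Cat91}), a surjection of $\pi_1(X)$ onto the group of a curve of genus at least two comes from a fibration onto a curve. M.~Gromov showed that nonzero $L^2$ cohomology in degree one is enough to produce such a fibration (\cite{Gr89}, \cite{ABR}). For larger values, the available criteria use either holomorphic $1$-forms \cite{Cat91}, or harmonic maps to targets subject to strong curvature conditions (\cite{Si80}, \cite{CT}).

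We give here a criterion for every value and every group. Let $\HH{k}(X,\rho)$ be the reduced $L^2$ cohomology of the $G$-covering of $X$ defined by $\rho$, and put
$$I^k(X,\rho)=\mathrm{Im}\big(H^k(G,\ell^2G)\longrightarrow \HH{k}(X,\rho)\big).$$
This space depends only on the homotopy type of $(X,\rho)$.

\begin{theo}\label{main}
Let $X$ be a projective manifold. If $I^k(X,\rho)\neq0$, then
$$\gd(X,\rho)=k.$$
\end{theo}

A purely topological hypothesis thus produces a fibration whose base has prescribed dimension. The most concrete case is the following.

\begin{theo}\label{SB}
Let $X$ be a projective manifold and $M$ a closed, connected, oriented, smooth aspherical manifold. Let $f:X\to M$ be a continuous map which is nonzero on $H^{\dim M}(M,\QQ)$.
\begin{enumerate}
\item The Singer conjecture holds for $M$: we have $b_k^{(2)}(M)=0$ if $2k\ne\dim M$.
\item Suppose that $\dim M=2d$ and $\chi(M)\neq0$. Then there are a modification $\mu:\widehat X\to X$, a holomorphic fibration $\gamma:\widehat X\to S$ onto a projective manifold of dimension $d$, and a continuous map $h:S\to M$ of nonzero degree, such that $f\circ\mu$ is homotopic to $h\circ\gamma$.
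\end{enumerate}
\end{theo}

For $d=1$ this is a form of the Siu--Beauville theorem. The condition $\chi(M)\ne0$ cannot be dropped, as a linear projection of a simple abelian surface onto a real $2$-torus shows.

From dimension three on, the fundamental group does not determine $\gd(X)$ in general \cite{Cl}. It does so as soon as its second $L^2$ Betti number is positive.

\begin{cor}\label{groups}
Let $X$ be a projective manifold with fundamental group $\Gamma$.
\begin{enumerate}
\item If $b_2^{(2)}(\Gamma)>0$, then $\gd(X)=2$. More generally, if $b_k^{(2)}(\Gamma)>0$ and $\pi_i(X)=0$ for $1<i<k$, then $\gd(X)=k$.
\item If $I^k(X,\mathrm{id})\ne0$ for some $k$, then all projective manifolds homotopy equivalent to $X$ have the same $\Gamma$-dimension.
\end{enumerate}
\end{cor}

For instance, the first statement applies when $\Gamma$ is the group of a closed aspherical $4$-manifold of positive Euler characteristic. We also obtain a topological splitting theorem, known for products of curves \cite{Cat00}.

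\begin{cor}\label{product}
Let $X$ be a projective manifold with nonzero topological Euler characteristic. If $X$ is homotopy equivalent to a product $M_1\times M_2$ of closed smooth aspherical manifolds, then $X\cong X_1\times X_2$, with $X_i$ projective and homotopy equivalent to $M_i$.
\end{cor}

These statements extend to the K\"ahler case by means of Campana's abelianity conjecture, a proof of which is given in the preprint \cite{OAb}. Only the next theorem depends on that preprint.

\begin{theo}[relying on \cite{OAb}]\label{kahler}
Theorems \ref{main} and \ref{SB} and Corollary \ref{groups} hold for compact K\"ahler manifolds.
\end{theo}

\begin{rem}
Question \ref{question} is not settled in full. Theorem \ref{main} says nothing when all the spaces $I^k$ vanish, and we do not prove that $\gd$ is always a homotopy invariant.
\end{rem}

The closest earlier vanishing theorems are those of Gromov for K\"ahler hyperbolic manifolds \cite{Gr91}, and of Deng and Wang for holomorphic forms in the presence of a generically large linear representation \cite{DW}. Both use a positive form with a primitive of controlled growth, which is not available for an arbitrary group. We work instead on the covering of $X\times X$ attached to the diagonal subgroup of $G\times G$. The diagonal lifts to it as a compact submanifold, and we apply the Hodge--Riemann relations after blowing it up. Several of the ideas involved are borrowed. The use of the Hodge index theorem to constrain compact subvarieties of a covering goes back to M.~Nori \cite{No}. The use of $L^2$ sections vanishing along such a subvariety is due to T.~Napier and M.~Ramachandran \cite{NR}. The form to which we apply these ideas is a Schwartz kernel, as in M.~Atiyah's $L^2$ index theorem \cite{At}.

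The first section proves a vanishing criterion valid on any infinite covering of a projective manifold. The second applies it to the diagonal and bounds the degree of an $L^2$ class in terms of $\Gamma$-dimensions. The third treats classes coming from the group and proves the statements above. Compact manifolds are assumed connected.

\section{Compact subvarieties of an infinite covering}

\subsection{$L^2$ Hodge theory}

Let $(W,\kappa)$ be a complete K\"ahler manifold of dimension $N$. We write $\HH{k}(W)$ for the space of closed $L^2$ forms of degree $k$, modulo the closure of the differentials of smooth compactly supported forms. It depends only on the quasi-isometry class of $\kappa$. We recall the standard facts, for which see \cite{Gr91} and \cite{Lu}.

Each class has a unique harmonic representative. It is smooth and minimizes the $L^2$ norm, and its norm is by definition the norm of the class. The pairing $\int a\wedge b$ is well defined and nondegenerate on classes. Bounded closed forms act by multiplication, and differentials of smooth compactly supported forms act by zero. The Hodge and Lefschetz decompositions hold. A class has type $(p,q)$ when it has a closed representative of that type, and
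$$\kappa^m:\HH{N-m}(W)\longrightarrow\HH{N+m}(W)$$
is bijective. Let $a$ be a class of type $(p,q)$ with $p+q=N-m$. If $a$ is primitive, that is $\kappa^{m+1}a=0$, then
\begin{equation}\label{HR}
\varepsilon\int\kappa^m\wedge a\wedge\bar a=m!\,\|a\|^2,\qquad \|\kappa^ma\|=m!\,\|a\|,
\end{equation}
where $\varepsilon=i^{p-q}(-1)^{(p+q)(p+q-1)/2}$.

\begin{rem}\label{pullback}
Let $R$ be a closed current which is smooth and $L^2$ outside a compact set. By de Rham regularization, $R$ differs from a smooth closed $L^2$ form by the differential of a compactly supported current. Hence $R$ vanishes on every smooth closed $L^2$ form whose class is zero. Applying this to direct images, we see that pulling back smooth representatives is well defined on classes in two cases: for a smooth map from a compact oriented manifold, and for a modification which is an isomorphism outside a compact set.
\end{rem}

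We need a mixed form of (\ref{HR}). We deduce it from the theorem of E.~Cattani \cite[Th.~4.4]{Ct}, which reads as follows in cohomological notation. Let $V$ be a finite-dimensional polarized Hodge--Lefschetz module of weight $N$. Let $L_1,\dots,L_{m+1}$ belong to its polarizing cone, with $m\le N-2$. If $a\in V^{p,q}$, $p+q=N-m$, and $L_1\cdots L_{m+1}a=0$, then $\varepsilon\int (L_1\cdots L_m a)\wedge\bar a\geq0$.

\begin{lem}\label{mixed}
Let $\Theta$ and $\theta$ be complete K\"ahler forms on a manifold of dimension $N$. Suppose that $\theta=c\,\Theta$ outside a compact set, for a constant $c>0$. Let $a$ be an $L^2$ class of type $(p,q)$, with $p+q=N-m$ and $m\ge1$. If $\theta\,\Theta^m a=0$, then
$$\varepsilon\int\theta\wedge\Theta^{m-1}\wedge a\wedge\bar a\ge0.$$
\end{lem}

\begin{proof}
If $p+q\le1$ the integrand is pointwise nonnegative, so assume $m\le N-2$.

The closed form $e=\theta-c\,\Theta$ is supported in the interior of a compact manifold with boundary $K$. Multiplication by $e$ kills every class whose harmonic representative is exact on $K$. It therefore has finite rank.

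Let $V$ be the subspace of $\HH{*}$ generated by $a$, $\bar a$ and the image of this operator, under the Lefschetz operator of $\Theta$ and its adjoint. It is finite-dimensional, bigraded and stable under conjugation. It is an $\mathfrak{sl}_2$-module, so $\dim V^{N-j}=\dim V^{N+j}$. It is stable under $e$, hence under $\theta$.

The K\"ahler forms in the real span of $\Theta$ and $\theta$ form a convex cone, and all are quasi-isometric to $\Theta$. For such a form $L$, the map $L^j:V^{N-j}\to V^{N+j}$ is injective, hence bijective, and (\ref{HR}) holds on the $L$-primitive classes of $V$. So $V$ is a polarized Hodge--Lefschetz module whose polarizing cone contains $\Theta$ and $\theta$. Cattani's theorem applies with $L_1=\theta$ and $L_2=\dots=L_{m+1}=\Theta$.
\end{proof}

\subsection{K\"ahler classes with large multiplicities}

For the rest of this section, $P$ is a projective manifold of dimension $N$, and $A$ is an ample line bundle on $P$ with a metric of positive curvature form $\kappa$. We fix a connected covering $W\to P$ of infinite degree, not necessarily Galois, and a compact complex submanifold $\Delta\subset W$. Let $W_0\to W$ be the blow-up of $\Delta$, with exceptional divisor $E$. Pull-backs of forms are omitted from the notation.

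For a compact smooth divisor $D$, we let $c(D)$ be the curvature form of a metric on $\mathcal O(D)$ for which the canonical section $s_D$ has norm $1$ outside a compact subset of a tubular neighbourhood of $D$. We normalize $dd^c$ so that $dd^c\log|s_D|^2=[D]-c(D)$.

Because $W$ has infinite volume, the class $\kappa-\ell E$ is big for every $\ell$, in the following sense.

\begin{lem}\label{poles}
For every $\ell>0$ there are a finite composition $\mu:\whw\to W_0$ of blow-ups with compact smooth centres, finitely many smooth projective divisors $D_i\subset\whw$, and numbers $d_i\ge0$ such that:
\begin{enumerate}
\item $\sum d_iD_i\geq\ell\,\mu^*E$;
\item for some smooth compactly supported function $u$, the form
$$\theta=\kappa-\sum d_i\,c(D_i)+dd^cu$$
is K\"ahler.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H$ be the space of $L^2$ holomorphic sections of $A^t$ on $W$. Let $B=\sum|s_j|^2$ be its Bergman function, where $(s_j)$ is an orthonormal basis. The metric $\kappa$ is complete and all local data come from the compact manifold $P$. So the $L^2$ estimates \cite{Dm} show that, for $t$ large and now fixed, $B$ is bounded below by a positive constant. In particular $\dim H=\int B=\infty$. By the Cauchy inequalities, $B$ and its derivatives are bounded. There is thus a constant $C\geq1$ with
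$$t\kappa+dd^c\log B\le C\kappa.$$

Choose an integer $\nu\geq2C\ell$. The sections vanishing to order at least $\nu$ along $\Delta$ form a closed subspace $H_\nu\subset H$. Its codimension is finite, since $\Delta$ is compact. Let $B_\nu$ be its Bergman function and put $\psi=\log(B_\nu/B)$. From $t\kappa+dd^c\log B_\nu\ge0$ we get $dd^c\psi\geq-C\kappa$.

The difference $B-B_\nu$ is a finite sum of squared norms of $L^2$ holomorphic sections. Hence $\psi$ tends to $0$ at infinity, together with its derivatives. By lifting a partition of unity from $P$, we find compactly supported cut-off functions $\chi$, equal to $1$ on any given compact set and uniformly bounded in $C^2$. If that set is large enough, $dd^c(\chi\psi)\ge-C\kappa$. Therefore
$$R=\kappa+\frac1{2C}\,dd^c(\chi\psi)\geq\frac\kappa2.$$

The base ideal $\mathfrak b$ of $H_\nu$ has compact zero set. By Hironaka's theorem there is a map $\mu$ as in the statement with $\mathfrak b\,\mathcal O_{\whw}=\mathcal O(-F)$, where $F$ has compact simple normal crossing support containing the exceptional locus over $W$. We have $F\ge\nu\,\mu^*E$. The components $D_i$ of $F$ are projective, since compact subvarieties of $W$ are finite over their images in $P$.

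On $\whw$, the current $R-\frac1{2C}[F]$ is a smooth form. It is at least $\kappa/2$ and has the shape required in (2). It becomes K\"ahler after subtracting a small multiple of a suitable curvature form of an effective exceptional divisor whose opposite is ample over $W$. This only increases the coefficients, so $\sum d_iD_i\ge F/2C\ge\ell\,\mu^*E$.
\end{proof}

\subsection{A vanishing criterion}

\begin{prop}\label{key}
Let $\Xi\in\HH{N-m}(W)$ be a primitive class of pure type, with $m\ge1$, and put $\delta=\kappa^m\Xi$. Suppose that $h^*\delta=0$ in $H^*(T,\CC)$ for every holomorphic map $h:T\to W$ from a projective manifold. Then the restriction of $\Xi$ to $\Delta$ is zero in $H^*(\Delta,\CC)$.
\end{prop}

\begin{proof}
We represent $\Xi$ and $\delta$ by harmonic forms, so that $\kappa\wedge\delta=0$ pointwise. Fix a tubular neighbourhood $U$ of $E$, relatively compact in a larger one. Choose $e=c(E)$ supported in $U$, and $x>0$, such that
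$$\Theta_0=\kappa-xe$$
is a K\"ahler form on $W_0$. Let $a_0\in\HH{N-m}(W_0)$ be the class with $\Theta_0^ma_0=\delta$.

\medskip
\noindent\textbf{Step 1: it suffices to show that $a_0|_E=0$.}
In that case $a_0$ has a smooth representative vanishing on $U$. This representative comes from a closed $L^2$ form $\Xi'$ on $W$ which vanishes near $\Delta$. As $\Theta_0=\kappa$ outside $U$, the class of $\kappa^m(\Xi'-\Xi)$ is zero on $W_0$. Pairing it with pulled-back classes, we see that it is zero on $W$. By the hard Lefschetz theorem, $\Xi$ and $\Xi'$ have the same class, and so $\Xi|_\Delta=0$.

Fix then a closed form $b$ of degree $N+m-2$ on $E$, and extend it to $U$ by the retraction. Let $\zeta$ be a harmonic form on $W_0$ such that $\Theta_0^m\wedge\zeta$ and $e\wedge b$ have the same class. We must prove the vanishing of the number
\begin{equation}\label{J}
J=\int_Ea_0\wedge b=\int_{W_0}a_0\wedge\Theta_0^m\wedge\zeta=\int_{W_0}\delta\wedge\zeta.
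\end{equation}

\medskip
\noindent\textbf{Step 2: an auxiliary primitive class.}
Fix $\ell>0$ and take $\whw$, $D_i$, $d_i$ and $\theta$ from Lemma \ref{poles}. Write $\mu^*E=\sum m_iD_i$, so that $d_i\ge\ell m_i$. For $0<\eta\le1$ consider the K\"ahler form
$$\Theta=\Theta_0+\eta\,\theta$$
on $\whw$. Norms are taken with respect to $\Theta$ unless indicated. Let $a$ be the $\Theta$-harmonic form such that $\Theta^m\wedge a$ has the class of $\delta$. It has the same type as $\Xi$.

By hypothesis $\delta$ is exact on each $D_i$, hence on a tubular neighbourhood of $D_i$. So the class $c(D_i)\,\delta$ is zero. Since $\kappa\wedge\delta=0$, the classes $\theta\delta$ and $\Theta\delta$ vanish too. In cohomology we thus have
\begin{equation}\label{three}
\Theta^{m+1}a=0,\qquad\theta\,\Theta^ma=0,\qquad(\Theta^ma)|_{D_i}=0.
\end{equation}

As $\Theta\geq\Theta_0$, a form pulled back from $W_0$ has pointwise norm at most its norm $|\cdot|_{\Theta_0}$ on $W_0$. By (\ref{HR}) and the minimality of harmonic forms,
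$$(m!)^2\|a\|^2\le\int_{\whw}|\delta|^2_{\Theta_0}\,dV_\Theta.$$
When $\eta\to0$, the right-hand side tends to $\int_{W_0}|\delta|^2_{\Theta_0}\,dV_{\Theta_0}$. Hence $\|a\|\le C_1$ for $\eta$ small. Here and below the constants $C_j$ depend neither on $\ell$ nor on $\eta$, although how small $\eta$ must be depends on $\ell$.

\medskip
\noindent\textbf{Step 3: the class $a$ is small on the divisors over $E$.}
For a bounded closed real $(1,1)$-form $v$, put
$$Q(v)=\varepsilon\int_{\whw}v\wedge\Theta^{m-1}\wedge a\wedge\bar a.$$
We have the following three facts.
\begin{itemize}
\item By Lemma \ref{mixed} and the second relation in (\ref{three}), $Q(\theta)\ge0$.
\item Since $0\le\kappa\le C_2\Theta_0\le C_2\Theta$, we have $Q(\kappa)\le C_3$.
\item Let $a_i$ be the harmonic representative of $a|_{D_i}$ on $(D_i,\Theta)$. As $\dim D_i=N-1$, the third relation in (\ref{three}) says that $a_i$ is primitive. Hence $Q(c(D_i))=(m-1)!\,\|a_i\|^2$ by (\ref{HR}).
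\end{itemize}
Now $Q(\theta)=Q(\kappa)-\sum d_i\,Q(c(D_i))$, and every term of the sum is nonnegative. We may therefore discard the divisors that do not lie over $E$, about which we know nothing else. We obtain
\begin{equation}\label{small}
\sum m_i\|a_i\|^2\le C_3/\ell.
\end{equation}

\medskip
\noindent\textbf{Step 4: conclusion.}
By (\ref{J}), $J=\int_{\whw}a\wedge\Theta^m\wedge\zeta$. By Remark \ref{pullback} and the Poincar\'e--Lelong formula,
$$J_\eta:=\int_{\whw}a\wedge\Theta_0^m\wedge\zeta=\int_{\whw}a\wedge e\wedge b=\sum m_i\int_{D_i}a_i\wedge b.$$
The Cauchy--Schwarz inequality gives
$$|J-J_\eta|^2\le C_4\int_{\whw}|\Theta^m-\Theta_0^m|^2_\Theta\;|\zeta|^2_{\Theta_0}\,dV_{\Theta_0+\theta}.$$
The first factor of the integrand is bounded independently of $\eta$. It tends to $0$ with $\eta$ outside the exceptional locus of $\mu$. So $J_\eta\to J$ by dominated convergence.

On the other hand, (\ref{small}) and the Cauchy--Schwarz inequality give
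$$|J_\eta|^2\le\frac{C_3}{\ell}\,\sup_E|b|_{\Theta_0}^2\,\sum m_i\vol_\Theta(D_i).$$
The last sum tends to $\vol_{\Theta_0}(E)$ when $\eta\to0$. Thus $|J|^2\le C_5/\ell$. Since $\ell$ is arbitrary, $J=0$.
\end{proof}

\section{$L^2$ cohomology of Galois coverings}

\subsection{Functoriality}

For a finite complex $X$, the space $\HH{k}(X,\rho)$ is the reduced cohomology of $X$ with coefficients in the local system $\ell^2G$. It is a homotopy functor. For a compact manifold it coincides with the $L^2$ cohomology of the principal $G$-covering $\wtx$ defined by $\rho$ (\cite{Do}, \cite{Lu}). If $\rho$ has image $G_0\ne G$, this covering is disconnected, and we get a Hilbert sum of copies of the space attached to $\pi_1(X)\to G_0$.

By elliptic estimates, an $L^2$ harmonic form $\alpha$ on $\wtx$ satisfies
\begin{equation}\label{elliptic}
\sum_{g\in G}\sup_{gK}|\alpha|^2\le C_K\|\alpha\|^2
\end{equation}
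for every compact set $K$, and the same holds for its derivatives. Its pull-back by the lift of a smooth map of compact manifolds is therefore $L^2$, and it represents the pulled-back class.

The pairing $\ell^2G\times\ell^2G\to\CC$ induces a functorial cup product
$$\HH{k}(X,\rho)\times\HH{k'}(X,\rho)\longrightarrow H^{k+k'}(X,\CC).$$
On a closed oriented manifold it is nondegenerate in complementary degrees.

\begin{lem}\label{injective}
Let $M$ be a closed oriented manifold and $\rho:\pi_1(M)\to G$ a homomorphism. If a map $f$ from a finite complex to $M$ is nonzero on $H^{\dim M}(M,\QQ)$, then $f^*$ is injective on $\HH{*}(M,\rho)$.
\end{lem}

\begin{proof}
Given $\alpha\ne0$, choose $\alpha'$ of complementary degree with $\alpha\cup\alpha'\neq0$. Then $f^*\alpha\cup f^*\alpha'=f^*(\alpha\cup\alpha')\ne0$.
\end{proof}

In particular, a surjective generically finite holomorphic map induces an injection.

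\subsection{The diagonal covering}

\begin{prop}\label{degree}
Let $X$ be a projective manifold of dimension $n$. Let $\mathcal U^j\subset\HH{j}(X,\rho)$ be the space of classes killed by every holomorphic map $T\to X$ from a projective manifold of dimension less than $n$. If $\mathcal U^j\ne0$, then
$$j\le2n-\gd(X,\rho).$$
\end{prop}

\begin{proof}
We may assume that $\rho$ is surjective. Put $k=2n-j$ and suppose that $k<\gd(X,\rho)$. Then $G$ is infinite and $r=n-k\ge1$. Let $\omega$ be a K\"ahler form in the class of a very ample line bundle.

The space $\mathcal U^j$ is closed, $G$-invariant and stable under the Hodge decomposition. Its elements are killed by every non-surjective holomorphic map from a projective manifold. Indeed, after a modification of the source, such a map factors through a resolution of its image, and Lemma \ref{injective} applies. Moreover $\omega\,\mathcal U^j=0$: if $\beta\in\mathcal U^j$, every cup product $\beta\cup\beta'$ vanishes on a smooth hyperplane section.

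By the hard Lefschetz theorem, there is a type $(p,q)$ with $p+q=k$ for which
$$\mathcal A=\{\alpha\ \text{harmonic, $L^2$, of type $(p,q)$}\ :\ \omega^r\wedge\alpha\in\mathcal U^j\}$$
is nonzero. This is a closed $G$-invariant space of primitive forms.

\medskip
\noindent\textbf{Step 1: construction of a kernel.}
Choose a point of $\wtx$ and a multivector at that point such that the resulting evaluation $\lambda:\mathcal A\to\CC$ is nonzero. Let $\alpha\in\mathcal A$ be the nonzero vector representing $\lambda$. By (\ref{elliptic}),
$$\sum_g|(\alpha',g\alpha)|^2=\sum_g|\lambda(g^{-1}\alpha')|^2\le C\|\alpha'\|^2\qquad(\alpha'\in\mathcal A).$$
Passing to the adjoint,
\begin{equation}\label{bessel}
\Big\|\sum_gc_g\,g\alpha\Big\|^2\le C\sum_g|c_g|^2\qquad(c\in\ell^2G).
\end{equation}

Let $W=(\wtx\times\wtx)/G$ be the quotient by the diagonal action. It is a connected infinite covering of $X\times X$, and we give it the form $\kappa=p_1^*\omega+p_2^*\omega$. The diagonal of $\wtx\times\wtx$ defines a compact submanifold $\Delta\cong X$ of $W$. Put
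$$\Xi=\sum_{g\in G}p_1^*(g\alpha)\wedge p_2^*(g\bar\alpha).$$
By (\ref{elliptic}) this series converges locally uniformly with its derivatives. Its sum descends to a primitive harmonic form of type $(k,k)$ on $W$.

For fixed $x\in\wtx$, inequality (\ref{bessel}) gives
$$\int_{\wtx}|\Xi(x,y)|^2\,dy\le C\sum_g|(g\alpha)(x)|^2.$$
Integrating over a fundamental domain, we find $\int_W|\Xi|^2\le C\|\alpha\|^2$. So $\Xi$ is $L^2$. With $\beta=\omega^r\wedge\alpha$, and since $\omega\wedge\beta=0$, we have
$$\delta:=\kappa^{2r}\wedge\Xi=\binom{2r}{r}\sum_{g}p_1^*(g\beta)\wedge p_2^*(g\bar\beta).$$
This form has degree $2j$.

\medskip
\noindent\textbf{Step 2: $\delta$ vanishes on compact subvarieties.}
Let $h:T\to W$ be a holomorphic map from a projective manifold, and let $h_1,h_2:T\to X$ be its two projections. Pulling back $\wtx\times\wtx\to W$, we get a $G$-covering $\widetilde T$ of $T$ and equivariant lifts $\tilde h_1,\tilde h_2:\widetilde T\to\wtx$. For a closed form $\phi$ on $T$, unfolding the sum gives
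$$\int_Th^*\delta\wedge\phi=\binom{2r}{r}\int_{\widetilde T}\tilde h_1^*\beta\wedge\tilde h_2^*\bar\beta\wedge\phi.$$
If $h_1$ or $h_2$ is not surjective, one of the two $L^2$ classes on the right is zero. Then $h^*\delta$ is exact.

Suppose that both are surjective. Choose a point $w\in h(T)$ whose second projection is very general in $X$. The fibre through $w$ of the first projection $h(T)\to X$ is a compact analytic subset of $\wtx$. By Theorem \ref{reduction} its dimension at $w$ is at most $n-\gd(X,\rho)$. Hence
$$\dim h(T)\le2n-\gd(X,\rho)<j,$$
and the form $h^*\delta$ is identically zero.

\medskip
\noindent\textbf{Step 3: contradiction.}
Proposition \ref{key}, with $N=2n$ and $m=2r$, shows that $\Xi|_\Delta$ is exact. But by (\ref{HR}),
$$\int_\Delta\Xi\wedge\omega^r=\int_{\wtx}\alpha\wedge\bar\alpha\wedge\omega^r\ne0.\qedhere$$
\end{proof}

\begin{cor}\label{support}
Let $X$ be a projective manifold and $\beta\in\HH{j}(X,\rho)$ a nonzero class. There is a holomorphic map $h:T\to X$ from a projective manifold such that
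$$h^*\beta\neq0\qquad\text{and}\qquad j\le2\dim T-\gd(T,\rho).$$
Moreover, either $h$ is the identity or $\dim T<\dim X$.
\end{cor}

\begin{proof}
Among the maps with $h^*\beta\ne0$, choose one with $\dim T$ minimal. Take the identity if this minimum is $\dim X$. Then apply Proposition \ref{degree} to $T$.
\end{proof}

\begin{rem}
Auxiliary manifolds $T$ cannot be avoided. Blowing up a point creates $L^2$ cohomology in degrees $2,4,\dots,2n-2$ and does not change the $\Gamma$-dimension. For the same reason, Theorem \ref{main} becomes false if $I^k$ is replaced by $\HH{k}$.
\end{rem}

\section{Classes coming from the group}

Let $G_0$ be the image of $\rho$. The projections $\ell^2G\to\ell^2G_0$ attached to the cosets are $G_0$-equivariant, and together they detect every nonzero reduced class. So the condition $I^k(X,\rho)\ne0$ is preserved when $G$ is replaced by $G_0$. This does not change $\gd(X,\rho)$, and we assume that $\rho$ is surjective whenever convenient.

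\subsection{Descent along a fibration}

We use the following standard property of the $\Gamma$-dimension. If $R\to Z$ is a surjective holomorphic map of compact K\"ahler manifolds and $\rho$ is defined on $\pi_1(Z)$, then
\begin{equation}\label{surj}
\gd(R,\rho)=\gd(Z,\rho).
\end{equation}
Indeed, a surjection between normal irreducible compact spaces has image of finite index on fundamental groups. So $\rho$ has finite image on a subvariety of $R$ exactly when it has finite image on its image in $Z$. The general fibres of the $\Gamma$-reduction of $R$ are thus components of the preimages of those of $Z$.

\begin{lem}\label{descent}
Let $X$ be a compact K\"ahler manifold and $f:X\to S$ a holomorphic fibration onto a projective manifold. Suppose that $\rho$ is surjective and has finite image on the fundamental group of the general fibre. Then there are a projective manifold $Z$ and a homomorphism $\rho_Z$ defined on $\pi_1(Z)$ such that
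$$\dim Z=\dim S,\qquad\gd(Z,\rho_Z)=\gd(X,\rho),$$
and $I^k(Z,\rho_Z)\ne0$ whenever $I^k(X,\rho)\ne0$. If $G$ is torsion-free, $\rho$ factors through $\pi_1(S)$.
\end{lem}

\begin{proof}
After modifying $X$ and $S$, we may assume that $f$ is a submersion over the complement $S^0$ of a simple normal crossing divisor $\sum\Sigma_i$. This changes neither the fundamental groups nor, by Lemma \ref{injective}, the non-vanishing of $I^k$. Put $X^0=f^{-1}(S^0)$. Since $\pi_1(X^0)\to\pi_1(X)$ is onto, the image of the group of a fibre is a finite normal subgroup $F$ of $G$. Put $G'=G/F$. Then $\rho$ induces a homomorphism $\pi_1(S^0)\to G'$.

Take a small holomorphic disc in $X$ whose centre maps to a general point of $\Sigma_i$ and whose other points lie in $X^0$. Its boundary is null-homotopic in $X$ and maps to a positive power of the loop around $\Sigma_i$. So this loop has finite order $o_i$ in $G'$. If $G$ is torsion-free, then $F$ is trivial and all $o_i=1$, which proves the last assertion.

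In general, Kawamata's covering lemma \cite{Ka} gives a projective manifold $Z$ and a finite surjective map $Z\to S$ under which the pull-back of each $\Sigma_i$ is divisible by $o_i$. The loops around the components of these pull-backs die in $G'$. We obtain $\rho_Z:\pi_1(Z)\to G'$.

Let $R$ be a K\"ahler resolution of the closure of $X^0\times_SZ$ in $X\times Z$. It surjects onto $Z$, and it is generically finite over $X$. The two homomorphisms $\pi_1(R)\to G'$ coming from $X$ and from $Z$ agree, because they agree on a dense Zariski open set. The equality of $\Gamma$-dimensions follows from (\ref{surj}) and the finiteness of $F$.

Since $F$ is finite, $\ell^2G'=(\ell^2G)^F$ is a direct summand of $\ell^2G$, and
$$H^k(G,\ell^2G)=H^k(G,\ell^2G')=H^k(G',\ell^2G').$$
A nonzero class of $I^k(X,\rho)$ therefore comes from a class of $H^k(G',\ell^2G')$. The latter is nonzero on $R$ by Lemma \ref{injective}, hence nonzero on $Z$.
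\end{proof}

\subsection{Determination of the $\Gamma$-dimension}

We first prove one of the two inequalities.

\begin{prop}\label{upper}
If $X$ is projective and $I^k(X,\rho)\ne0$, then $k\le\gd(X,\rho)$.
\end{prop}

\begin{proof}
Consider all pairs $(T,\rho_T)$, with $T$ projective and the target group arbitrary, for which $I^k(T,\rho_T)\ne0$. Choose one with $d=\dim T$ minimal. Lemma \ref{descent}, applied to a holomorphic model of the $\Gamma$-reduction, shows that every such pair has $\Gamma$-dimension at least $d$. In particular $\gd(X,\rho)\geq d$ and $\gd(T,\rho_T)=d$.

By minimality, a nonzero class of $I^k(T,\rho_T)$ is killed by every map from a projective manifold of dimension less than $d$. Proposition \ref{degree} gives $k\le2d-d=d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n=\dim X$, let $\omega$ be a K\"ahler form, and let $\alpha\in I^k(X,\rho)$ be nonzero. By Proposition \ref{upper}, $k\le\gd(X,\rho)\le n$. The class $\beta=\omega^{n-k}\alpha$ is nonzero by the hard Lefschetz theorem. Corollary \ref{support} gives a map $h:T\to X$ with $h^*\beta\ne0$ and
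$$2n-k\le2\dim T-\gd(T,\rho).$$
As $h^*\beta$ is a multiple of $h^*\alpha$, the class $h^*\alpha\in I^k(T,\rho)$ is nonzero. So $\gd(T,\rho)\ge k$, again by Proposition \ref{upper}. This forces $\dim T\ge n$, and $h$ is the identity. The displayed inequality now reads $\gd(X,\rho)\le k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
Suppose that $\pi_i(X)=0$ for $1<i<k$, which is no condition when $k=2$. A classifying space for $\Gamma$ is then obtained from $X$ by attaching cells of dimension at least $k+1$. Both spaces have the same finite $k$-skeleton. Hence $I^k(X,\mathrm{id})$ is the quotient of the $\ell^2$ cocycles of degree $k$ of the classifying space by the closure of the coboundaries. Its von Neumann dimension is $b_k^{(2)}(\Gamma)$, and Theorem \ref{main} gives (1). Statement (2) follows from the same theorem and the homotopy invariance of $I^k$.
\end{proof}

\subsection{Maps to aspherical manifolds}

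\begin{proof}[Proof of Theorem \ref{SB}]
Put $G=\pi_1(M)$ and $\rho=f_*$. Since $M$ is a classifying space for $G$, Lemma \ref{injective} identifies $\HH{k}(M,\mathrm{id})$ with $I^k(X,\rho)$. If $b_k^{(2)}(M)\ne0$, then also $b^{(2)}_{\dim M-k}(M)\ne0$ by Poincar\'e duality. Theorem \ref{main} gives
$$k=\gd(X,\rho)=\dim M-k.$$
This proves (1).

If $\chi(M)\ne0$, some $L^2$ Betti number of $M$ is nonzero, so $\gd(X,\rho)=d$. Let $\mu:\widehat X\to X$ be a modification on which the $\Gamma$-reduction becomes a holomorphic fibration $\gamma:\widehat X\to S$ onto a projective manifold. The group $G$ is torsion-free, so $\rho$ factors through $\pi_1(S)$ by Lemma \ref{descent}. As $M$ is aspherical, there is a map $h:S\to M$ such that $h\circ\gamma$ is homotopic to $f\circ\mu$. The latter map is nonzero on $H^{2d}(M,\QQ)$, so $h$ has nonzero degree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{product}]
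The manifolds $M_i$ are orientable and have nonzero Euler characteristic. Apply Theorem \ref{SB} to the two projections. On a common modification $\widehat X$ we get fibrations $\gamma_i:\widehat X\to S_i$, and maps $h_i:S_i\to M_i$, with $\dim S_1+\dim S_2=\dim X$. The composite
$$\widehat X\longrightarrow S_1\times S_2\longrightarrow M_1\times M_2$$
has degree $\pm1$, so the first map is birational. As $X$ is aspherical, it contains no rational curve. The resulting birational map $\varphi:S_1\times S_2\dashrightarrow X$ is therefore a morphism. It induces the same homomorphism as $h_1\times h_2$ on fundamental groups.

A holomorphic map from a smooth compact curve to $X$ is constant if and only if it is trivial on fundamental groups. Indeed, it is then null-homotopic and has degree zero against a K\"ahler class. Let $S_i\to X_i$ be the Stein factorization of the restriction of $\varphi$ to a copy of $S_i$. It follows that $\varphi$ contracts a curve if and only if both of its projections map to points in $X_1$ and $X_2$.

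So $\varphi$ and $S_1\times S_2\to X_1\times X_2$ are morphisms with connected fibres onto normal projective varieties, and they contract the same curves. Hence $X\cong X_1\times X_2$. The factors are smooth and aspherical, and $\pi_1(X_i)$ is identified with $\pi_1(M_i)$.
\end{proof}

\subsection{The K\"ahler case}

Three further results are needed here.
\begin{enumerate}
\item A countable group with an infinite amenable normal subgroup has no $L^2$ cohomology in the sense of J.~Cheeger and M.~Gromov \cite{CG}. That cohomology is the inverse limit of the reduced $\ell^2$ cohomologies of the finite subcomplexes of a classifying space.
\item The general fibre of a holomorphic model of the algebraic reduction of a compact K\"ahler manifold is special \cite{Ca04}.
\item A special compact K\"ahler manifold has virtually abelian fundamental group \cite{OAb}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{kahler}]
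Let $X$ be compact K\"ahler, with $\rho$ surjective and $I^k(X,\rho)\neq0$. The classifying map of $\rho$ lands in a finite subcomplex, so by (1) the group $G$ has no infinite amenable normal subgroup.

After a modification, the algebraic reduction is a holomorphic fibration onto a projective manifold. The image in $G$ of the group of its general fibre is normal, and it is virtually abelian by (2) and (3). It is therefore finite. Lemma \ref{descent} gives a projective pair $(Z,\rho_Z)$ with $I^k(Z,\rho_Z)\ne0$. By Theorem \ref{main},
$$\gd(X,\rho)=\gd(Z,\rho_Z)=k.$$
Moreover the $\Gamma$-reduction factors through the algebraic reduction, so its base has a projective model. The proofs of Theorem \ref{SB} and Corollary \ref{groups} now apply without change.
\end{proof}

\end{document}
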